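\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\iprod}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\sag}{sag}
\DeclareMathOperator{\polylog}{polylog}

\title{\bfseries Almost-Linear Running Times for Optimal Transport\\ in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute an exactly optimal transport plan for the squared Euclidean cost between two weighted sets of $n$ points in $\R^3$ in deterministic time $O(n^{1+\delta})$, for every fixed $\delta>0$, when coordinates and masses are polynomially bounded integers. For arbitrary distributions on $n$ points of the unit cube we reach additive error $\epsilon$ in time $O(n^{1+\delta}/\epsilon^{\delta})$. All earlier exact bounds known to us for general point sets exceed $n^{3/2}$, and even checking that a dual solution is feasible took time about $n^{4/3}$.

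The algorithm reduces the problem to logarithmically many sparse minimum-cost flows. It rests on a new covering theorem: the small entries of a three-dimensional matrix of reduced costs can be covered by submatrices of small entries so that each row and column is used a subpolynomial number of times.

We also show that the result cannot be extended to four dimensions without a breakthrough. Any exponent below $4/3$ there would give the same exponent for Hopcroft's point--line incidence problem.
\end{abstract}

\section{Introduction}

We study discrete optimal transport. Given non-negative vectors $r,c\in\R^n$ with equal sums and a cost matrix $C$, the task is to solve
\begin{equation}\label{eq:ot}
\min_{X\in\mathcal U(r,c)}\iprod{C}{X},\qquad
\mathcal U(r,c)=\{X\in\R_{\ge0}^{n\times n}: X\ones=r,\ X^T\ones=c\}.
\end{equation}
Blanchet, Jambulapati, Kent and Sidford \cite{BJKS18} asked for the optimal running time of this problem. For costs in $[0,1]$ they reached additive error $\epsilon$ in time $\widetilde O(n^2/\epsilon)$. When $C$ is an explicit matrix the question is now essentially settled, since minimum-cost flow can be solved exactly in almost-linear time \cite{CKL22,BCK23}.

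In many applications, however, $C$ is never written down. The input consists of points $a_1,\dots,a_n$ and $b_1,\dots,b_n$ in $\R^d$, and the cost is $C_{ij}=\norm{a_i-b_j}^2$. The value of \eqref{eq:ot} is then the squared $2$-Wasserstein distance. The input has size $O(n)$, so time $n^2$ is no longer optimal in any obvious sense.

The case $d=3$ is the one needed for shapes, fluids and volumetric images, and it presents a difficulty that is absent in the plane. The power diagram defined by a dual solution can have quadratic complexity. Checking whether a dual solution is feasible amounts to $n$ halfspace emptiness queries in $\R^4$, for which the best known time has been about $n^{4/3}$ since the early 1990s \cite{AESW91,Mat92}. In this paper we solve the entire transport problem in almost-linear time.

\subsection{Contributions and Overview}

Our algorithm applies to the following class of costs. It contains the squared Euclidean costs in $\R^3$, because $\norm{a-b}^2=\norm a^2+\norm b^2-\iprod{2a}{b}$.

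\begin{definition}[Three-dimensional matrix]\label{def:3d}
A finite matrix $S$ is \emph{three-dimensional} if
\[
S_{ij}=f_i+g_j-\iprod{a_i}{b_j}\qquad\text{for some } f_i,g_j\in\R \text{ and } a_i,b_j\in\R^3 .
\]
Algorithms receive such a matrix through the data $f,g,a,b$.
\end{definition}

\begin{theorem}\label{thm:main}
Fix $\delta>0$. Let $C$ be a three-dimensional $n\times n$ matrix with entries in $[0,U]$. Suppose that its data and the entries of $r$ and $c$ are integers of absolute value at most $U$. Then an integral optimal solution of \eqref{eq:ot} and an optimal dual solution can be computed deterministically in time $O(n^{1+\delta}U^{\delta})$.
\end{theorem}

The plan is returned as a list of its non-zero entries. For $U=n^{O(1)}$, the running time is $O(n^{1+\delta})$ for every $\delta>0$. Unit masses give a minimum-cost perfect matching. For real inputs in the unit cube, Corollary~\ref{cor:additive} gives additive error $\epsilon$ in time $O(n^{1+\delta}/\epsilon^\delta)$.

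Subtracting a feasible dual solution from $C$ leaves a matrix of reduced costs that is three-dimensional and \emph{non-negative}. Our main technical contribution is that all such matrices can be compressed.

\begin{definition}[Cover]
A \emph{rectangle} of a matrix $S$ is the product of a set of rows and a set of columns. A \emph{$(t,t')$-cover} is a family of rectangles that together contain every entry of value at most $t$ and contain no entry greater than $t'$. Its \emph{load} is the largest number of rectangles that use any one row or column.
\end{definition}

\begin{theorem}\label{thm:cover}
For every $\delta>0$ there is a constant $A_\delta$ such that, for every $t\in(0,1]$, every three-dimensional matrix with entries in $[0,1]$ has a $(t,2t)$-cover of load at most $A_\delta\, t^{-\delta}$.
\end{theorem}

The idea of the proof is as follows. Call a row and a column near if their entry is at most $t$. For each row, consider the convex hull of the points $b_j$ of its near columns. If the hull is close to a segment, its columns fall into few groups, and the row can be passed to few smaller subproblems. If the hull is thick in all directions, it almost determines the row.

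The remaining hulls are flat. Flat hulls of nearly the same shape are stacked in a linear order, because only one direction is transverse to them. At any one scale of this order, a hull can touch later hulls only along a single line. On the other hand, a column with many essentially different near rows must create such contacts at a constant fraction of all scales. Comparing these two facts lets us charge every near pair either to its row or to its column.

Our last contribution shows that the dimension three is a natural limit. Theorem~\ref{thm:cover} is false in dimension four, and Theorem~\ref{thm:hard} reduces Hopcroft's problem to exact transport in $\R^4$.

The results have three limitations. The constants depending on $\delta$ are enormous. The dependence on $U$ is subpolynomial, not polylogarithmic. Finally, we do not treat the unsquared Euclidean cost in $\R^3$.

Section~\ref{sec:prev} discusses earlier work and Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:flow} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:cover}, which is proved in Section~\ref{sec:cover}. Section~\ref{sec:hard} contains the hardness reduction.

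\section{Previous Work}\label{sec:prev}

One line of work treats the cost as an arbitrary matrix \cite{BJKS18,Qua19,JST19,CKL22,BCK23}. These algorithms read all $n^2$ entries.

A second line uses geometry and settles for approximation, with polynomial dependence on $1/\epsilon$. For the squared Euclidean cost, examples are the kernel method of \cite{ABRW18} and the planar algorithm of \cite{LR21}.

The third line, to which this paper belongs, uses geometry to obtain exact solutions. Sharathkumar and Agarwal \cite{SA12} compute an optimal matching of integer points with $\widetilde O(n^{3/2})$ operations on a dynamic weighted nearest neighbor structure. With the structure of \cite{AM95}, this takes time $O(n^{11/6+\delta})$ in $\R^3$. For distributions on a full regular grid with $n$ cells, Jacobs and Phillips \cite{JP26} obtain time $n^{4/3+o(1)}$ in $\R^3$. Theorem~\ref{thm:main} improves this special case as well. Table~\ref{tbl} summarizes these bounds.

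\begin{table}[ht]
\centering
\caption{\textbf{Running times for squared Euclidean costs in $\R^3$.} Additive errors refer to points in the unit cube. Exact bounds assume polynomially bounded integer data.}\label{tbl}
\smallskip
\begin{tabular}{|l|l|c|r|}
\hline
Method & Guarantee & Running time & Paper\\ \hline
Packing LP, matrix scaling & additive $\epsilon$ & $\widetilde O(n^2/\epsilon)$ & \cite{BJKS18,Qua19}\\
Kernel approximation & additive $\epsilon$ & $\widetilde O(n/\epsilon^{O(1)})$ & \cite{ABRW18}\\
Minimum-cost flow & exact & $n^{2+o(1)}$ & \cite{CKL22,BCK23}\\
Scaling, nearest neighbors & exact, unit masses & $O(n^{11/6+\delta})$ & \cite{SA12,AM95}\\
Separable flow network & exact, full grid & $n^{4/3+o(1)}$ & \cite{JP26}\\ \hline
Covers of reduced costs & additive $\epsilon$ & $O(n^{1+\delta}/\epsilon^\delta)$ & \textbf{This paper}\\
Covers of reduced costs & exact & $O(n^{1+\delta})$ & \textbf{This paper}\\ \hline
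\end{tabular}
\end{table}

Several of our ingredients are borrowed. Replacing a complete bipartite graph by a star goes back to Feder and Motwani \cite{FM95}. Cabello, Cheng, Cheong and Knauer \cite{CCCK24} combined this with almost-linear flow algorithms to solve geometric bottleneck matching, and theirs is the closest earlier approach. The range searching covers they use would have size about $n^{8/5}$ for our matrices, since they make no use of non-negativity.

Repeatedly solving an approximation of the reduced problem is a form of cost scaling \cite{GT89}; see also the boosting framework of \cite{Zuz23}. The clusters of Lemma~\ref{lem:clusters} are a version of Macbeath regions, or nets in the Hilbert metric, as used in \cite{AbM18}. The treatment of flat hulls was suggested by the fact that the points where a convex function on $\R^3$ has a two-dimensional subdifferential lie on countably many curves \cite{Alb94}.

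\section{Preliminaries}\label{sec:prelim}

Logarithms are in base two and $\norm\cdot$ is the Euclidean norm. Constants in $O(\cdot)$ may depend on $\delta$, and we assume $\delta<1$ and $U\geq 2$. We write $S_{i\cdot}$ and $S_{\cdot j}$ for rows and columns. Our algorithm handles rational numbers with $O(\log(nU))$ bits, and the cost of this arithmetic is absorbed in the factor $(nU)^\delta$.

Three-dimensional matrices are closed under transposition, scaling, taking submatrices, and adding a constant to a row or a column. The columns of such a matrix lie, together with $\ones$, in a linear space of dimension at most five.

We use two known results. The first is Blaschke's theorem: a compact convex set in the plane with width at least $\gamma$ in every direction contains a disc of radius $\gamma/3$ \cite{YB61}. The second is the following.

\begin{theorem}[See \cite{CKL22,BCK23}]\label{thm:mcf}
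Consider a feasible minimum-cost flow problem with $Z$ arcs whose demands, capacities and costs are integers bounded by $W$. An integral optimal flow and integral optimal vertex potentials can be computed deterministically in time $Z^{1+o(1)}\polylog W$.
\end{theorem}

Here integrality of the flow can be enforced by flow rounding \cite{KP15}. The potentials are shortest path distances in the residual graph, which the same algorithm computes.

We also need the fact that a bounded matrix of low rank has few essentially different rows.

\begin{lemma}\label{lem:round}
Let $S$ be three-dimensional with entries in $[0,\theta]$, and let $0<\eta\le1$. With a linear number of arithmetic operations, the rows can be split into at most $(32/\eta)^5$ classes so that two rows of one class differ by at most $\eta\theta$ in every entry. The same holds for the columns. Consequently, for $0<t\le\theta$ the matrix has a $(t,2t)$-cover of load at most $(64\theta/t)^5$.
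\end{lemma}

\begin{proof}
The column $S_{\cdot j}$ is a linear function of $v_j=(1,g_j,b_j)\in\R^5$. Run Gaussian elimination on the vectors $v_j$, always choosing as pivot a vector whose entry in the current coordinate has the largest modulus. There are at most five pivots $j_1,j_2,\dots$, and all multipliers have modulus at most one. By induction, the $k$-th reduced pivot is a combination of $v_{j_1},\dots,v_{j_k}$ whose coefficients have $\ell_1$ norm at most $2^{k-1}$. Hence every column is a combination of the pivot columns with coefficients of $\ell_1$ norm at most $31$. Classifying row $i$ by the integers $\lfloor 31S_{ij_k}/(\eta\theta)\rfloor$ proves the first claim.

For the last claim take $\eta=t/(2\theta)$, and keep each product of a row class and a column class that contains an entry of value at most $t$.
\end{proof}

\section{Solving by Covers and Minimum-Cost Flow}\label{sec:flow}

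In this section we prove Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:cover}. We first reduce exact transport to approximating reduced costs within a constant factor.

A \emph{priced cover} of $S$ is a family of rectangles containing all entries, each with a non-negative integer price. Its \emph{size} is the sum, over its rectangles, of their numbers of rows and columns. Let $D_{ij}$ be the least price of a rectangle containing $(i,j)$. The priced cover is a \emph{$\kappa$-approximation} if $D\le S\le\kappa D$ entry-wise.

\begin{theorem}\label{thm:reduction}
Suppose that an oracle, given a three-dimensional $n\times n$ matrix with integer data of size $O(U)$ and entries in $[0,2U]$, returns a $\kappa$-approximation of size at most $Z$ in time $\mathcal T$. Then the problem of Theorem~\ref{thm:main} can be solved in time
\[
O\big(\kappa\log(nU)\big)\cdot\big(\mathcal T+Z^{1+o(1)}\polylog(nU)\big).
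\]
\end{theorem}

\begin{proof}
We maintain integer vectors $x\in[-U,0]^n$ and $y\in[0,U]^n$, initially zero, such that
\[
S_{ij}=C_{ij}-x_i-y_j\ge0\qquad\text{for all } i,j.
\]
The matrix $S$ is three-dimensional with entries in $[0,2U]$. Every plan $X$ satisfies $\iprod SX=\iprod CX-\iprod rx-\iprod cy$. Thus $G=\min_X\iprod SX$ is the gap between the optimum and the value of the dual solution $(x,y)$. It is a non-negative integer, initially at most $nU^2$.

In each round, call the oracle on $S$ and discard all rectangles with price above $2U$, which does not change $D$. Build a network with a source of supply $r_i$ for each row, a sink of demand $c_j$ for each column, and a hub for each rectangle. Each row of a rectangle has an arc to the hub, with cost equal to the price. The hub has an arc of cost zero to each column of the rectangle. All capacities exceed the total supply. The distance from $i$ to $j$ is $D_{ij}$, so the minimum cost of a flow is $V=\min_X\iprod DX$, and $V\le G\le\kappa V$. Solve this flow problem by Theorem~\ref{thm:mcf}.

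If $V=0$, then $G=0$ and $(x,y)$ is optimal. Pairing the incoming and outgoing flow greedily at each hub gives an integral plan $X$ with at most $Z$ non-zero entries and $\iprod DX=0$. Then $\iprod SX=0$, so $X$ is optimal and we stop.

If $V>0$, the potentials give integer vectors $x',y'$ with $x'_i+y'_j\le D_{ij}\le S_{ij}$ and $\iprod r{x'}+\iprod c{y'}=V$. The pair $(x+x',y+y')$ is therefore feasible, and its gap is $G-V\le(1-1/\kappa)G$.

It remains to restore the bounds on this new pair, which we again call $(x,y)$. Shift $x$ and $y$ by opposite constants so that $\max_ix_i=0$. This preserves the dual value, and feasibility now gives $y\le U$. Replace each $y_j$ by $\max(y_j,0)$, and then each $x_i$ by $\max(x_i,-U)$. Both steps preserve feasibility because $C\ge0$, and neither decreases the dual value.

Since $G$ is an integer, it reaches zero within $O(\kappa\log(nU))$ rounds.
\end{proof}

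To implement the oracle, we apply Theorem~\ref{thm:cover} only to matrices of constant size. For this reason its proof need not be algorithmic.

\begin{lemma}\label{lem:oracle}
For every $\delta>0$, the oracle of Theorem~\ref{thm:reduction} can be implemented with $\kappa=O(1)$, size $O(nU^\delta)$, and $O(nU^\delta)$ arithmetic operations.
\end{lemma}

\begin{proof}
Choose an integer $\alpha\ge2$ with $A_{\delta/2}(8\alpha/3)^{\delta/2}\le\alpha^\delta$. Let $L$ be the least integer with $\alpha^L\ge16U$, and set $\theta_k=\alpha^{L-k}$ for $0\le k\le L+1$. We construct $(\theta_k/8,\theta_k)$-covers $\mathcal C_k$ of load at most $\alpha^{\delta k}$. The cover $\mathcal C_0$ consists of the whole matrix.

To obtain $\mathcal C_{k+1}$, process each rectangle of $\mathcal C_k$ as follows. Apply Lemma~\ref{lem:round} with $\eta=1/(8\alpha)$. This gives $O(1)$ classes of rows and of columns, and members of one class differ by at most $\theta_{k+1}/8$.Choose one representative from each class. By Theorem~\ref{thm:cover}, scaled by $\theta_k$, the submatrix of representatives has a $(3\theta_{k+1}/8,\,6\theta_{k+1}/8)$-cover of load at most $\alpha^\delta$. Find one by exhaustive search, and replace each representative by its class. Every entry is within $2\theta_{k+1}/8$ of its representative entry, so the result is a $(\theta_{k+1}/8,\theta_{k+1})$-cover of the rectangle. The union of these covers is $\mathcal C_{k+1}$. The total size and the total work are $O(\sum_kn\alpha^{\delta k})=O(nU^\delta)$.

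Give the rectangles of $\mathcal C_k$ price $\lceil\theta_{k+1}/8\rceil$ for $k\le L$, and give those of $\mathcal C_{L+1}$ price zero. The latter contain only integers smaller than one, hence only zeros. It follows that $S\le8\alpha D$.

Conversely, every zero entry is covered by $\mathcal C_{L+1}$. A positive entry satisfies $\theta_{k+1}/8<S_{ij}\le\theta_k/8$ for some $k\le L$. It is covered by $\mathcal C_k$, at price $\lceil\theta_{k+1}/8\rceil\le S_{ij}$. Hence $D\le S$.
\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:reduction} and Lemma~\ref{lem:oracle}, with $\delta/2$ in place of $\delta$. For real inputs we obtain the following, counting arithmetic and rounding on the input numbers at unit cost.

\begin{corollary}\label{cor:additive}
Let $r,c$ be probability vectors on $n$ points of $[0,1]^3$ each, with squared Euclidean costs. For fixed $\delta>0$ and any $\epsilon\in(0,1)$, a plan whose cost is within $\epsilon$ of the optimum can be computed in time $O(n^{1+\delta}/\epsilon^\delta)$.
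\end{corollary}

\begin{proof}
Let $Q$ be an integer of order $n/\epsilon$, with a sufficiently large constant. Rounding coordinates to multiples of $1/Q$ changes each cost by $O(1/Q)$. Choose non-negative integer vectors $\hat r\le Qr$ and $\hat c\le Qc$, each with sum $Q-n$. Solve the resulting integer instance by Theorem~\ref{thm:main}, with $U=O(Q^2)$ and $\delta/3$ in place of $\delta$. Divide the plan by $Q$ and route the remaining mass $n/Q$ greedily. Since all costs lie in $[0,3]$, both the change of marginals and the final routing contribute error $O(n/Q)$.
\end{proof}

\section{Covering by Rods and Clusters}\label{sec:cover}

In this section we prove Theorem~\ref{thm:cover}. Throughout, $S$ is three-dimensional with entries in $[0,1]$. We begin by showing that columns lying close to a segment are cheap to handle.

\begin{definition}[Rod]
A set $Y$ of columns is a \emph{$\tau$-rod} if there are columns $j_0,j_1$ such that each $j\in Y$ satisfies
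\[
\norm{S_{\cdot j}-(1-\lambda)S_{\cdot j_0}-\lambda S_{\cdot j_1}}_\infty\le\tau
\qquad\text{for some }\lambda\in[0,1].
\]
Rods of rows are defined in the same way.
\end{definition}

\begin{lemma}\label{lem:clusters}
There is an absolute constant $K$ such that, for every $\tau\in(0,1/2]$, the columns can be partitioned into clusters with the following properties.
\begin{enumerate}
\item[(a)] If $S_{ij}\le\tau$ and $j'$ lies in the cluster of $j$, then $S_{ij'}\le7\tau$.
\item[(b)] Every $\tau$-rod meets at most $K\log(1/\tau)$ clusters.
\end{enumerate}
The same holds for the rows.
\end{lemma}

\begin{proof}
Let $z_j=S_{\cdot j}+\tau\ones$. These vectors lie in a space of dimension at most five. Call two positive vectors \emph{$q$-close} if all their coordinate ratios lie in $[1/q,q]$. Choose a maximal set of \emph{centers} among the $z_j$, no two of which are $2$-close, and assign each column to a $2$-close center. Two columns of one cluster are $4$-close, which proves (a).

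For (b), let $j_0,j_1$ define the rod and put $z(\lambda)=(1-\lambda)z_{j_0}+\lambda z_{j_1}$. Two vectors with entries at least $\tau$ that differ by at most $\tau$ in each entry are $2$-close. So each $z_j$ in the rod is $2$-close to some $z(\lambda)$.

Suppose that $\lambda\le1/2$; the other case is symmetric. If $\lambda\le\tau$, then $z(\lambda)$ is $2$-close to $z(0)$. Otherwise it is $2$-close to $z(2^{-k})$, where $\lambda\le2^{-k}<2\lambda$ and thus $1\le k\le\log(1/\tau)$. Hence the center of every cluster meeting the rod is $8$-close to one of at most $4\log(1/\tau)$ vectors $z^*$.

Fix $z^*$ and use the norm $v\mapsto\max_i|v_i|/z^*_i$. The centers that are $8$-close to $z^*$ have norm at most $8$. Any two of them have a coordinate ratio above $2$, so their distance exceeds $1/8$. By comparing volumes, there are at most $129^5$ of them. We may take $K=4\cdot129^5$.
\end{proof}

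Given $t$, call a pair $(i,j)$ \emph{near} if $S_{ij}\le t$. The next lemma is the heart of the paper.

\begin{lemma}\label{lem:dichotomy}
Let $\beta\in(0,1)$ and $\tau\in(0,1/2]$. There are constants $T\ge1$ and $B\ge1/\tau$, depending only on $\tau$, such that for $0<t\le1/(2B)$ the near pairs can be divided into \emph{rich} and \emph{poor} pairs with the following properties.
\begin{enumerate}
\item[(i)] For each row $i$ there is a non-empty finite list of $\tau$-rods of columns such that, whenever $(i,j)$ is rich, $j$ lies in at least a $\beta$ fraction of the rods in the list.
\item[(ii)] For each column $j$, the rows $i$ for which $(i,j)$ is poor are covered by at most $T\,t^{-\beta\log(e^3/\beta)}$ sets, each of which is a $Bt$-rod.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
\[
\gamma=\frac{\tau}{20},\qquad \rho=\frac{\gamma^2}{300},\qquad B=\frac{100}{\rho\gamma}.
\]
In particular $t\le\rho/2$. For a row with no rich pairs, the list in (i) consists of the empty rod.

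\medskip\noindent\textbf{Step 1: Normalization.}
We may assume that both $\{a_i\}$ and $\{b_j\}$ have diameter at most $4$. To see this, translate so that some $b_{j_0}$ is zero, which only changes $f$. Among the $b_j$, choose a basis $b_{j_1},b_{j_2},\dots$ of their span that has maximum volume. By Cramer's rule, all coordinates of the $b_j$ in this basis lie in $[-1,1]$. Replace $b_j$ by these coordinates and $a_i$ by $(\iprod{a_i}{b_{j_k}})_k$, padding with zeros if necessary. This preserves $S$. Moreover,
\[
|\iprod{a_i-a_{i'}}{b_{j_k}}|=|S_{ij_0}-S_{ij_k}-S_{i'j_0}+S_{i'j_k}|\le2 .
\]
Both sets now lie in cubes of side $2$, and so have diameter less than $4$.

Let $J_i$ be the set of columns near row $i$. We record one consequence of the normalization:
\begin{equation}\label{eq:line}
\text{if $Y\subseteq J_i$ and all $b_j$ with $j\in Y$ lie within $2\gamma$ of one line, then $Y$ is a $\tau$-rod.}
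\end{equation}
Indeed, let $j_0,j_1\in Y$ have the extreme projections onto the line. For each $j\in Y$ there is $\lambda\in[0,1]$ such that $v=b_j-(1-\lambda)b_{j_0}-\lambda b_{j_1}$ has norm at most $4\gamma$. For a row $l$ put $e_l=S_{lj}-(1-\lambda)S_{lj_0}-\lambda S_{lj_1}$. Then $|e_i|\le t$ and $e_l-e_i=\iprod{a_i-a_l}{v}$. Hence $|e_l|\le t+16\gamma\le\tau$.

\medskip\noindent\textbf{Step 2: Types.}
Cut the cube containing the $b_j$ into $O(\rho^{-3})$ cells of diameter at most $\rho$. The \emph{type} of row $i$ is the set of cells containing some $b_j$ with $j\in J_i$. The number $T$ of possible types depends only on $\tau$. We treat each non-empty type separately, and prove (ii) for it without the factor $T$.

Let $R$ be the set of rows of one type, and let $F_i$ be the convex hull of $\{b_j:j\in J_i\}$. For $i,l\in R$, every point of $F_i$ is within $\rho$ of $F_l$. Fix $i_0\in R$ and write $F=F_{i_0}$.

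\emph{Solid types.} Suppose that $F$ has width at least $\gamma$ in every direction. For $i\in R$ we have $S_{ij}-S_{i_0j}=H(b_j)$ for an affine function $H$; call its gradient $v$. Since $S\ge0$, we have $H\ge-t$ on $F$ and $H\le t$ on $F_i$. Therefore
\[
-t\le H\le t+\rho\norm v\quad\text{on } F .
\]
The width assumption gives $\gamma\norm v\le2t+\rho\norm v$, so $\norm v\le4t/\gamma$. Thus $|H(b_j)|\le t+5\norm v\le Bt$ for every column $j$, and all of $R$ is a single $Bt$-rod. We declare all near pairs of this type poor.

If the type is not solid, rotate both point sets so that $F$ has width less than $\gamma$ in the third coordinate. Write
\[
a_i=(u_i,s_i),\qquad b_j=(w_j,\sigma_j),\qquad u_i,w_j\in\R^2,
\]
and let $W_i\subset\R^2$ be the projection of $F_i$ onto the first two coordinates.

\emph{Thin types.} Suppose that $W_{i_0}$ has width less than $\gamma$ in some direction. Then $F$ lies within $\gamma$ of a line, and every $F_i$ with $i\in R$ lies within $2\gamma$ of it. By \eqref{eq:line}, $J_i$ is a $\tau$-rod. We declare all near pairs of this type rich, and the list for row $i$ consists of $J_i$ alone.

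\emph{Flat types.} In the remaining case $W_{i_0}$ contains a disc of radius $\gamma/3$, by Blaschke's theorem. Translate the points $b_j$, adjusting $f$, so that this disc is centered at $0$ and the third coordinate has modulus at most $\gamma/2$ on $F$. For $i\in R$, the support function of $W_i$ is at least $\gamma/3-\rho\ge\gamma/4$ in every unit direction. Thus, for all $i\in R$,
\begin{equation}\label{eq:flat}
W_i\supseteq\{w:\norm w\le\gamma/4\},\qquad
|\sigma_j|\le\gamma\ \text{ for } j\in J_i,\qquad
\norm{w_j}\le4\ \text{ for all } j .
\end{equation}
The rest of the proof concerns a flat type.

\medskip\noindent\textbf{Step 3: A convex function of one variable.}
Let $\varphi$ be the piecewise linear convex function whose graph is the lower convex hull of the points $(s_i,f_i)$, $i\in R$. We claim that
\begin{equation}\label{eq:hull}
\varphi(s_i)\le f_i\le\varphi(s_i)+t\qquad\text{for } i\in R .
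\end{equation}
Since $0\in W_i$, some convex combination of the columns in $J_i$ has average $w_j$ equal to zero. Averaging the entries of these columns gives numbers $\bar g,\bar\sigma$ such that $f_l+\bar g-s_l\bar\sigma$ is non-negative for all $l$ and at most $t$ for $l=i$. So the line $s\mapsto s\bar\sigma-\bar g$ lies below $\varphi$ and has value at least $f_i-t$ at $s_i$. This proves \eqref{eq:hull}.

Define the \emph{sag} of an interval as the largest vertical distance between $\varphi$ and its chord over that interval. By convexity, passing to a subinterval cannot increase the sag. Furthermore,
\begin{equation}\label{eq:split}
\text{an interval of sag at most $\mu$ is a union of at most three intervals of sag at most $\mu/2$.}
\end{equation}
To see this, let $h$ be the chord minus $\varphi$. It is concave with values in $[0,\mu]$. Cut at the endpoints of the interval $\{h\ge\mu/2\}$, if it is non-empty. On each piece $h$ varies by at most $\mu/2$, and this variation bounds the sag of the piece.

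Consider rows $i,l,i'\in R$ with $s_i\le s_l\le s_{i'}$, and choose $\lambda\in[0,1]$ with $s_l=(1-\lambda)s_i+\lambda s_{i'}$. Define an affine function on $\R^2$ by
\[
\Gamma_{i,l,i'}(w)=(1-\lambda)f_i+\lambda f_{i'}-f_l-\iprod{(1-\lambda)u_i+\lambda u_{i'}-u_l}{w}.
\]
In the corresponding combination of rows, the terms involving $g_j$ and $\sigma_j$ cancel. So for every column $j$,
\begin{equation}\label{eq:gamma}
\Gamma_{i,l,i'}(w_j)=(1-\lambda)S_{ij}+\lambda S_{i'j}-S_{lj}.
\end{equation}
The function $\Gamma=\Gamma_{i,l,i'}$ has the following properties.
\begin{enumerate}
\item[(P1)] $\Gamma\ge-t$ on $W_l$. This follows from \eqref{eq:gamma} for $j\in J_l$, because $S\ge0$.
\item[(P2)] If $\sag[s_i,s_{i'}]\le\mu$ and $\mu\ge t$, then $|\Gamma(0)|\le2\mu$ and $\norm{\nabla\Gamma}\le12\mu/\gamma$. Indeed, $\Gamma(0)\le\mu+t$ by \eqref{eq:hull}, and $\Gamma(0)-\frac\gamma4\norm{\nabla\Gamma}\ge-t$ by (P1) and \eqref{eq:flat}.
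\item[(P3)] If $\sag[s_i,s_{i'}]>0$, then $l$ can be chosen so that $\Gamma(0)\ge\sag[s_i,s_{i'}]$. Indeed, the sag is attained at a breakpoint of $\varphi$, which is a point $(s_l,f_l)$ with $f_l=\varphi(s_l)$.
\end{enumerate}
By \eqref{eq:gamma} we have $\Gamma(w_j)\le1$ for all $j$, and $0$ is in the convex hull of the $w_j$. So (P3) shows that every sag is at most $1$.

Put $\mu_k=2^{-k}$, and let $M\ge1$ be the largest integer with $\mu_M\ge t/\rho$. For $0\le k<M$, call a near pair $(i,j)$ with $i\in R$ \emph{active at level $k$} if there is a \emph{witness} $i'\in R$ such that
\[
(i',j)\text{ is near},\qquad s_{i'}>s_i,\qquad \mu_k/2<\sag[s_i,s_{i'}]\le\mu_k .
\]
We declare the pair rich if it is active at $\beta M$ or more levels, and poor otherwise.

\medskip\noindent\textbf{Step 4: Proof of (i).}
Fix $i\in R$, and let $Y_k$ be the set of columns $j$ for which $(i,j)$ is active at level $k$. It suffices to show that each $Y_k$ is a $\tau$-rod, since then $Y_0,\dots,Y_{M-1}$ is the required list. Assume that $Y_k$ is non-empty and write $\mu=\mu_k$, so that $t\le\rho\mu$.

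Take $j\in Y_k$ with witness $i'$, and take any $l\in R$ with $s_i\le s_l\le s_{i'}$. The point $w_j$ lies in $W_i$, and hence within $\rho$ of $W_l$. By (P1) and (P2), $\Gamma_{i,l,i'}(w_j)\ge-t-12\rho\mu/\gamma$. Since $S_{ij},S_{i'j}\le t$, equation \eqref{eq:gamma} gives
\begin{equation}\label{eq:squeeze}
0\le S_{lj}\le2t+\frac{12\rho\mu}{\gamma}\le\frac{\gamma\mu}{20}.
\end{equation}

Among all witnesses of all columns of $Y_k$, let $i_1$ have the smallest value $s_{i_1}$. By (P3) there is $l\in R$ with $s_i\le s_l\le s_{i_1}$ such that $\Gamma=\Gamma_{i,l,i_1}$ satisfies $\Gamma(0)>\mu/2$. By the choice of $i_1$, the bound \eqref{eq:squeeze} applies to each of the three rows $i,l,i_1$ for \emph{every} $j\in Y_k$. Therefore
\[
|\Gamma(w_j)|\le\gamma\mu/20\qquad\text{for all } j\in Y_k .
\]
Comparing this with $\Gamma(0)>\mu/2$ and using $\norm{w_j}\le4$, we get $\norm{\nabla\Gamma}\ge\mu/10$. So each $w_j$ with $j\in Y_k$ lies within $\gamma/2$ of the line $\{\Gamma=0\}$. As $|\sigma_j|\le\gamma$, the points $b_j$ lie within $2\gamma$ of a line in $\R^3$. By \eqref{eq:line}, $Y_k$ is a $\tau$-rod.

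\medskip\noindent\textbf{Step 5: Proof of (ii).}
Fix a column $j$. The \emph{span} of a non-empty set $P\subseteq R$ is the smallest interval containing all $s_i$ with $i\in P$. We build a tree of depth $M$ whose nodes at depth $k$ partition the rows of $R$ near $j$, and have spans of sag at most $\mu_k$. The root consists of all these rows. Empty sets are omitted.

Let $P$ be a node at depth $k<M$, and let $i^+\in P$ have the largest value $s_{i^+}$. The rows $i\in P$ for which $(i,j)$ is \emph{not} active at level $k$ form a single child. To verify the invariant, let $i$ be the row of this child with the smallest $s_i$. The sag of $[s_i,s_{i^+}]$ is at most $\mu_k$. It is in fact at most $\mu_k/2$, since otherwise $i^+$ would be a witness for $(i,j)$. This interval contains the span of the child. The remaining rows of $P$, which are active at level $k$, are split into at most three children by \eqref{eq:split}.

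Every leaf is a $Bt$-rod. Indeed, let $i,i'$ be rows of the leaf at the two ends of its span, and let $l$ be any of its rows. By \eqref{eq:gamma}, (P2), \eqref{eq:flat} and $\mu_M<2t/\rho$,
\[
\norm{(1-\lambda)S_{i\cdot}+\lambda S_{i'\cdot}-S_{l\cdot}}_\infty
\le2\mu_M+\frac{48\mu_M}{\gamma}\le\frac{100\,t}{\rho\gamma}=Bt .
\]

If $(i,j)$ is poor, the path from the root to the leaf containing $i$ enters an active child fewer than $\beta M$ times. The number of such leaves is at most
\[
\sum_{p\le\beta M}\binom Mp3^p
\le\beta^{-\beta M}\sum_{p=0}^M\binom Mp(3\beta)^p
=\beta^{-\beta M}(1+3\beta)^M
\le(e^3/\beta)^{\beta M}.
\]
Since $2^M\le1/t$, this is at most $t^{-\beta\log(e^3/\beta)}$.
\end{proof}

We now combine the two lemmas. Poor pairs are covered at once, and rich pairs are passed to submatrices with smaller entries.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Let $\Lambda(t)$ be the least number such that every three-dimensional matrix with entries in $[0,1]$ has a $(t,2t)$-cover of load at most $\Lambda(t)$. By Lemma~\ref{lem:round}, $\Lambda(t)\le(64/t)^5$. Choose first $\beta$ and then $\tau\le1/8$ so small that
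\[
\beta\log(e^3/\beta)\le\frac\delta2,\qquad
N:=\frac{K\log(1/\tau)}{\beta}\le\frac12(7\tau)^{-\delta}.
\]
Let $T$ and $B$ be given by Lemma~\ref{lem:dichotomy}, and suppose that $t\le1/(2B)$.

\emph{Poor pairs.} Cluster the rows by Lemma~\ref{lem:clusters} with parameter $Bt$. For each cluster, form the rectangle consisting of its rows and all columns that make a poor pair with one of them. Its entries are at most $7Bt$. Each row lies in one such rectangle. By (ii), each column lies in at most $Tt^{-\delta/2}K\log(1/t)$ of them. Replace each rectangle by the $(t,2t)$-cover of Lemma~\ref{lem:round}, which has load at most $(448B)^5$. This covers all poor pairs with load at most $A't^{-\delta}$, where $A'$ depends only on $\delta$.

\emph{Rich pairs.} Cluster the columns by Lemma~\ref{lem:clusters} with parameter $\tau$. For each cluster, form the rectangle consisting of its columns and all rows that make a rich pair with one of them. Its entries are at most $7\tau$, since $t\le\tau$. Each column lies in one such rectangle.

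Now fix a row $i$. Every cluster whose rectangle contains $i$ meets at least a $\beta$ fraction of the rods in the list from (i), while each rod meets at most $K\log(1/\tau)$ clusters. By double counting, $i$ lies in at most $N$ rectangles. Each rectangle, divided by $7\tau$, is a three-dimensional matrix with entries in $[0,1]$. So it has a $(t,2t)$-cover, in the original units, of load at most $\Lambda(t/(7\tau))$.

Altogether, for $t\le1/(2B)$,
\[
\Lambda(t)\le N\,\Lambda\!\left(\frac t{7\tau}\right)+A't^{-\delta},
\qquad\text{and hence}\qquad
t^\delta\Lambda(t)\le\frac12\left(\frac t{7\tau}\right)^{\delta}\Lambda\!\left(\frac t{7\tau}\right)+A'.
\]
For $1/(2B)<t\le1$ we have $t^\delta\Lambda(t)\le(128B)^5$. Since $7\tau<1$, induction gives $t^\delta\Lambda(t)\le\max\{2A',(128B)^5\}$ for all $t\in(0,1]$.
\end{proof}

We note one consequence outside of algorithms. The general upper bound on the number of vertex--facet incidences of a four-dimensional polytope with $n$ vertices and facets is $O(n^{4/3})$ \cite{ES91}. Whether a linear bound holds is the fatness problem of \cite{EKZ03}. For polynomially bounded integer coordinates we get an almost-linear bound.

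\begin{corollary}
A four-dimensional polytope with integer vertices in $[-U,U]^4$ and with $n$ vertices and facets in total has $O(nU^\delta)$ vertex--facet incidences, for every fixed $\delta>0$.
\end{corollary}

\begin{proof}
Each facet has an integer inequality $\iprod hv\le h_0$ with $\norm h_\infty=O(U^3)$. Split the facets into eight groups according to the position and sign of a largest coordinate of $h$ in modulus. Within a group, the slacks $(h_0-\iprod hv)/\norm h_\infty$ at the vertices $v$ form a three-dimensional matrix. Its entries lie in $[0,8U]$, and its non-zero entries are $\Omega(U^{-3})$. By Theorem~\ref{thm:cover}, with $\delta/4$ in place of $\delta$, the zeros are covered by all-zero rectangles with load $O(U^\delta)$. Three vertices lie on at most two common facets. So each rectangle has at most two rows or at most two columns, and its number of entries is at most twice its number of rows and columns.
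\end{proof}

\section{Hardness Reduction}\label{sec:hard}

In this section we show that the situation changes in four dimensions. \emph{Hopcroft's problem} asks whether any of $n$ given points in the plane lies on any of $n$ given lines. The best bound known to us, also for polynomially bounded integer inputs, is $O(n^{4/3})$ \cite{CZ22}.

The link is the following lifting, which Erickson \cite{Eri96} used for halfspace emptiness in $\R^5$. For a point $(p,q)$ and a line with slope $m$ and intercept $h$,
\begin{equation}\label{eq:lift}
(q-mp-h)^2=q^2+h^2-\iprod ab,\qquad a=(p^2,pq,q,p),\quad b=(-m^2,2m,2h,-2mh).
\end{equation}
This already shows that Theorem~\ref{thm:cover} fails in dimension four. There are polynomially bounded integer configurations with $\Omega(n^{4/3})$ incidences. The matrix \eqref{eq:lift} has no $2\times2$ block of zeros, so covering its zeros by all-zero rectangles requires load $\Omega(n^{1/3})$.

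To obtain a statement about all algorithms, we add heavy masses that fix the optimal dual solution. Rohatgi \cite{Roh19} gave earlier hardness reductions for transport in growing dimension.

\begin{theorem}\label{thm:hard}
Suppose that an optimal plan for squared Euclidean costs on $n$ points of $\R^4$, with polynomially bounded integer coordinates and masses, can be computed in time $\mathcal T(n)$. Then Hopcroft's problem with polynomially bounded integer coordinates and coefficients can be solved in time $\mathcal T(O(n))+O(n\log n)$.
\end{theorem}

\begin{proof}
Vertical lines are handled by sorting. Translate so that every point has $p\ge1$, and let $U$ bound all coordinates and coefficients. A point not on a line has vertical distance at least $1/U$ from it. Stretch the second coordinate by $4U^2$, and round all slopes and intercepts to the nearest integer. Rounding changes each vertical distance by at most $U$. So incident pairs now have distance at most $U$, and all other pairs have distance at least $3U$. It therefore suffices to find a vertically nearest line for each input point.

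Write lines as pairs $(m,h)$, and let $H$ be a large integer. For each input line, create a path
\[
(m,h)\ \text{---}\ (H,h)\ \text{---}\ (H+h,0)\ \text{---}\ (H,0).
\]
The two middle nodes are new, and the last is a root shared by all paths. This is a tree with $O(n)$ nodes. Consecutive lines on the path meet at the integer points $(0,h)$, $(1,H+h)$ and $(0,0)$, respectively. Since input points have $p\ge1$, a polynomially bounded $H$ ensures that no added line is nearest to an input point.

The sources are the input points, each with mass $1$, and the meeting point of each tree edge, with mass $2n$. The sinks are the tree nodes. Node $v$ has mass $n\deg(v)$, and the root has an additional mass $n$. Map sources and sinks to $\R^4$ as in \eqref{eq:lift}. Then $\norm{a-b}^2$ equals twice the squared vertical distance, plus a term depending only on the source and a term depending only on the sink. So the optimal plans are those minimizing the total squared vertical distance.

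There is a plan in which every source uses only lines that are vertically nearest to it. Send each input point to a nearest line. For a tree edge $e$, let $n_e\le n$ be the number of input points sent into the subtree below $e$. The source of $e$, which lies on both of its lines, sends $n-n_e$ to the child and $n+n_e$ to the parent. A node $v$ other than the root then receives exactly $n\deg(v)$, and the root receives its additional $n$.

Consequently, every optimal plan sends each input point only to vertically nearest lines, and we can read off the answer.
\end{proof}

In particular, a running time of $O(n^{4/3-\eta})$ for exact transport in $\R^4$, for some $\eta\in(0,1/3)$, would give the same running time for Hopcroft's problem.

\end{document}
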